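\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Ramp and plateau for $\beta$-ensembles]{Universality of the ramp and plateau in the structure function of $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the $\beta$-ensemble on the real line with a regular one-cut analytic potential, we study the statistic $\sum_j e^{\ii t\lambda_j}$ at times $t=N\tau$, which are comparable with the inverse level spacing. Its variance is the averaged structure function, or connected spectral form factor. For every $\beta>0$ we prove that this variance is asymptotic to $N\int\rho(x)S(\tau/\rho(x);\beta)\,dx$, where $\rho$ is the equilibrium density and $S$ is the structure function of the Sine$_\beta$ process. We also prove that the statistic is asymptotically a complex Gaussian, with convergence of all moments. No average over time is taken. This extends the ramp--plateau formula of Br\'ezin and Hikami from the Gaussian unitary ensemble to all $\beta$ and all such potentials. For $\beta\le4$ every $\tau>0$ is allowed. For $\beta>4$ finitely many explicit times may have to be excluded, and this cannot be avoided: in the Gaussian ensemble the normalised variance at the Heisenberg time has a finite limit if and only if $\beta<8$. The proof rests on two exact identities for an interlacing family of circular ensembles.
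\end{abstract}

\maketitle

\section{Introduction}\label{S1}

\subsection{Context of the problem --- the local density formula}\label{S1.1}
A standard way to compare a spectrum with random matrix theory is through the Fourier transform of its eigenvalue density. We consider this quantity for the $\beta$-ensembles, in which $\lambda_1,\dots,\lambda_N\in\R$ have probability density proportional to
\begin{equation}\label{ens}
\prod_{j<l}|\lambda_j-\lambda_l|^\beta\prod_{j=1}^N e^{-\beta NV(\lambda_j)/2},\qquad\beta>0 .
\end{equation}
Throughout, $V$ is real analytic, $\inf V''>-\infty$, and $V(x)\ge(2+c)\log(1+|x|)$ for large $|x|$ and some $c>0$. We assume the regular one-cut case. This means that the equilibrium density $\rho$ is supported on an interval $[x_-,x_+]$, that it equals $\sqrt{(x-x_-)(x_+-x)}$ times a positive analytic function there, and that $V(x)/2-\int\log|x-y|\rho(y)\,dy$ attains its minimum only on $[x_-,x_+]$.

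For $\tau>0$ and a bounded smooth function $g:\R\to\mathbb C$ put
\begin{equation}\label{Z}
Z_N(\tau;g)=\sum_{j=1}^N g(\lambda_j)e^{\ii N\tau\lambda_j}.
\end{equation}
When $g=1$, the mean $\E|Z_N|^2$ is the spectral form factor at time $N\tau$, and $\Var Z_N=\E|Z_N|^2-|\E Z_N|^2$ is the averaged structure function of \cite{Fo21}. Other choices of $g$ select an energy window. The linear growth and later saturation of these quantities, called the ramp and the plateau, are widely used as a test for quantum chaos \cite{C+17}.

In the bulk, (\ref{ens}) converges locally to the Sine$_\beta$ process \cite{VV09,KS09,BEY14a}. Take this process with unit density, and let $\rho_{(2)}(x)$ be its two-point function. Its structure function $S(\xi)=S(\xi;\beta)$ is the Fourier transform of $\rho_{(2)}(x)-1+\delta(x)$. Equivalently,
\begin{equation}\label{Sdef}
\Var\sum_j\varphi(x_j)=\frac1{2\pi}\int_{\R}|\hat\varphi(\xi)|^2S(\xi;\beta)\,d\xi,\qquad
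\hat\varphi(\xi)=\int_\R\varphi(x)e^{-\ii\xi x}\,dx,
\end{equation}
for $\varphi\in C_c^\infty(\R)$. It is shown in Proposition \ref{pS} that $S$ is a locally integrable function, continuous off $2\pi\Z$.

Near $x$ the eigenvalues have density $N\rho(x)$, so that (\ref{Z}) probes the wave number $\tau/\rho(x)$. If different parts of the spectrum contribute independently, then $N^{-1}\Var Z_N$ should tend to
\begin{equation}\label{local}
\cS_g(\tau)=\int_{x_-}^{x_+}|g(x)|^2\rho(x)\,S\Big(\frac{\tau}{\rho(x)};\beta\Big)\,dx .
\end{equation}
This reasoning goes back to Br\'ezin and Hikami \cite{BH97}; see also \cite{Li18} and \cite[Appendix]{Fo21b}. They confirmed it for the Gaussian unitary ensemble by an exact identity, which was generalised in \cite{Ok19,Fo21}. Exact formulas have also settled the Laguerre unitary ensemble \cite{Fo21b} and Dyson Brownian motion on $U(N)$ \cite{FKLZ}.

Much less is known without a determinantal or Pfaffian structure. For Wigner matrices, Cipolloni, Erd\H os and Schr\"oder \cite{CES23} reach an intermediate time scale, far below $N$. For general $\beta$, the central limit theorems of \cite{BL18,La21,Li26} concern test functions which vary slowly on the scale of the spacing. The bounds of Jiang and Matsumoto \cite{JM15} for the circular ensemble reach times of order $N$, but do not identify a limit there. Numerical studies for general $\beta$ are in \cite{BFSW24,We26}. We know of no proof of (\ref{local}), at any fixed $\tau$, for any $\beta\notin\{1,2,4\}$.

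Bulk universality does not suffice. It describes pairs of eigenvalues at distance $O(1/N)$, which are the pairs that survive an average over $\tau$. At a fixed $\tau$ all $N^2$ pairs contribute, and the distant ones must cancel to within $o(N)$.

Our main result proves (\ref{local}) and gives the limiting distribution as well. For $m\ge1$, let $r_m$ be the largest multiplicity of a solution $x\in(x_-,x_+)$ of $2\pi m\rho(x)=\tau$, with $r_m=1$ if there is no solution. Call $\tau$ \emph{admissible} if
\begin{equation}\label{adm}
\frac1{r_m}+\frac{4m^2}{\beta}>1\qquad\text{for all }m\ge1 .
\end{equation}
For $\beta\le4$ every $\tau$ is admissible. For $\beta>4$ a time can fail (\ref{adm}) only if it is $2\pi m$ times a critical value of $\rho$ with $4m^2<\beta$, so there are finitely many exceptions.

\begin{theorem}\label{T1}
Let $\beta>0$ and let $\tau>0$ be admissible. Then $\cS_g(\tau)<\infty$, and $N^{-1/2}Z_N(\tau;g)$ converges, in distribution and with all mixed moments, to a centred complex Gaussian $\mathcal Z$ with $\E\mathcal Z^2=0$ and $\E|\mathcal Z|^2=\cS_g(\tau)$. In particular
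\[
\lim_{N\to\infty}\frac1N\Var Z_N(\tau;g)=\lim_{N\to\infty}\frac1N\E|Z_N(\tau;g)|^2=\cS_g(\tau).
\]
\end{theorem}

Thus $|Z_N|^2/N$ has an exponential limit law. This is the precise form of Prange's observation \cite{Pr97} that the form factor is not self-averaging.

\subsection{Context of the problem --- ramp, plateau, Heisenberg time}\label{S1.2}
For $\beta=2$ one has $S(\xi;2)=\min(|\xi|/2\pi,1)$, and the ramp and plateau can be read off from (\ref{local}). For general $\beta$ there is no elementary formula for $S$. Its small $\xi$ expansion is studied in \cite{FJM00,Fo21}, and $\rho_{(2)}$ has been characterised by Qu and Valk\'o \cite{QV25}. Both features nevertheless persist.

\begin{proposition}\label{P2}
For every $\beta>0$,
\[
\cS_g(\tau)=\frac{\tau}{\pi\beta}\int_{x_-}^{x_+}|g|^2\,dx+O(\tau^2)\quad(\tau\to0),\qquad
\lim_{\tau\to\infty}\cS_g(\tau)=\int_{x_-}^{x_+}|g|^2\rho\,dx .
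\]
\end{proposition}

Between the two regimes lies the Heisenberg time $\tau_H=2\pi\max\rho$. Haldane's theory \cite{Ha81} predicts oscillating terms $|x|^{-4m^2/\beta}\cos2\pi mx$ in $\rho_{(2)}$. For $\beta>2$ the first of these was recently established by Assiotis \cite{As26}. Such terms correspond to singularities $|\xi-2\pi m|^{4m^2/\beta-1}$ of $S$, and (\ref{adm}) is the condition for these to be integrable in (\ref{local}). At the Heisenberg time the condition with $m=1$ is necessary.

\begin{theorem}\label{T3}
Let $\tau=\tau_H$ and suppose that $1/r_1+4/\beta\le1$. Then $N^{-1}\Var Z_N(\tau;1)\to\infty$.
\end{theorem}

In the Gaussian case $V(x)=2x^2$ we have $\rho(x)=\frac2\pi\sqrt{1-x^2}$ and $\tau_H=4$. Here $r_m=2$ if $\tau=4m$, and $r_m=1$ otherwise. The two theorems then give the following.

\begin{corollary}\label{C4}
For the Gaussian $\beta$-ensemble and $\tau_b>0$,
\begin{equation}\label{gauss}
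\lim_{N\to\infty}\frac1N\Var Z_N(4\tau_b;1)=\frac2\pi\int_{-1}^1\sqrt{1-x^2}\;S\Big(\frac{2\pi\tau_b}{\sqrt{1-x^2}};\beta\Big)\,dx<\infty,
\end{equation}
unless $\tau_b$ is an integer with $8\tau_b^2\le\beta$. At $\tau_b=1$ the limit is finite if and only if $\beta<8$.
\end{corollary}

For $\beta=2$ and $\tau_b<1$ the right side of (\ref{gauss}) is $\frac2\pi(\tau_b\sqrt{1-\tau_b^2}+\arcsin\tau_b)$, the formula of \cite{BH97}.

Section \ref{S2} develops the tools, which concern the circular ensemble. We use the model of Killip and Nenciu \cite{KN04}, in the form given by Killip and Stoiciu \cite{KS09}, and rotate its boundary condition. This produces interlacing circular ensembles, as in the bead process of Najnudel and Vir\'ag \cite{NV21}. The new point is that this motion expresses a rapidly oscillating linear statistic as an integral of fluctuations of Dirichlet weights. The representation gives square root cancellation, and also an explicit integration by parts formula.

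In Section \ref{S3} we map (\ref{ens}) onto the circle. Changes of variable were used to prove universality in \cite{Sh14,BFG15}. Ours is singular at the edges, and produces a density which is large but slowly varying. We then use Stein's method, applied to smooth statistics of $\beta$-ensembles in \cite{LLW19}, here in its local dependence form. The main result quoted about (\ref{ens}) is the rigidity theorem of Bourgade, Erd\H os and Yau \cite{BEY14}.

\section{Identities for the circular $\beta$-ensemble}\label{S2}

\subsection{The method}\label{S2.1}
Put $\kappa=\beta/2$, $\T=\R/2\pi\Z$ and $e_n(\theta)=e^{\ii n\theta}$. For $u$ on $\T$ write $\langle u\rangle=\frac1{2\pi}\int_0^{2\pi}u$ and $\|u\|_2^2=\langle|u|^2\rangle$. The constants $c,C>0$ do not depend on $N$, which is taken large. The circular $\beta$-ensemble is the law on $\T^N$ with density proportional to $\prod_{i<l}|\sin\frac12(\theta_i-\theta_l)|^\beta$.

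Under a probability measure $P$, let $\eta,\alpha_1,\alpha_2,\dots$ be independent. Here $\eta$ is uniform on $[0,2\pi)$, and $\alpha_j$ is rotation invariant in the unit disc with $P(|\alpha_j|^2>x)=(1-x)^{\kappa j}$. Define Blaschke products by
\begin{equation}\label{B}
B_1(z)=z,\qquad B_{j+1}(z)=z\,\frac{B_j(z)-\bar\alpha_j}{1-\alpha_jB_j(z)} .
\end{equation}
We regard $B_j$ as a function on $\T$. Then $B_j=e^{\ii\psi_j}$, where $\psi_j$ increases by $2\pi j$ over a period and
\begin{equation}\label{psi}
\psi_1(\theta)=\theta,\qquad\psi_{j+1}=\psi_j+\theta+\Delta_j,\qquad\Delta_j=-2\arg(1-\alpha_jB_j).
\end{equation}
For $s\in\R$ define $\theta_i(s)$ and $w_i(s)$ by
\begin{equation}\label{flow}
\psi_N(\theta_i(s))=\eta+s+2\pi i,\qquad w_i(s)=\frac{d\theta_i(s)}{ds}=\frac1{\psi_N'(\theta_i(s))}.
\end{equation}
Note that $\theta_i(2\pi)=\theta_{i+1}(0)$. Sums over $i$ run over one period, and we omit the argument $s$ when $s=0$.

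\begin{lemma}\label{lKN}
For each $s$, the configuration $\theta(s)$ in $\T$ is a circular $\beta$-ensemble. Conditionally on it, the weights $w_i(s)$ have the Dirichlet distribution with all parameters $\kappa$. Moreover
\begin{equation}\label{cot}
\sum_iw_i(s)\cot\frac{\theta-\theta_i(s)}2=\cot\frac{\psi_N(\theta)-\eta-s}2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega=e^{-\ii(\eta+s)}$. By (\ref{B}), the Schur parameters of $\omega B_N(z)/z$ are $-\omega\bar\alpha_{N-1},\dots,-\omega\bar\alpha_1,\omega$. By Geronimus' theorem \cite{Si05}, these are the Verblunsky coefficients of the probability measure with Carath\'eodory function $(1+\omega B_N)/(1-\omega B_N)$. That measure is $\sum_iw_i(s)\delta_{\theta_i(s)}$, and taking boundary values gives (\ref{cot}). The coefficients have the same joint law as $\alpha_{N-1},\dots,\alpha_1,e^{\ii\eta}$. By \cite[Prop.~4.2]{KN04}, this law corresponds to atoms forming a circular $\beta$-ensemble, with independent Dirichlet weights.
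\end{proof}

For a function $u$ on $\T$ set
\[
F_s[u]=\sum_iu(\theta_i(s)),\qquad A_s[u]=\sum_iw_i(s)u(\theta_i(s)),\qquad W_s[u]=A_s[u]-\frac1NF_s[u],
\]
and $F=F_0$.

For a random $X$ and a deterministic $Y$, we write $X\prec Y$ if
\[
\|X\|_{L^p(P)}\le(Cp\log N)^CY\qquad\text{for all }p\ge2,
\]
uniformly in any parameters. This relation is preserved by sums, integrals and finite products, and by maxima of $N^C$ variables. For martingale differences, $X_j\prec Y_j$ implies $\sum X_j\prec(\sum Y_j^2)^{1/2}$, by Burkholder's inequality. If $X\prec1$, then for each $\epsilon>0$ we have $P(|X|>N^\epsilon)\le e^{-N^c}$. Conversely, a variable bounded by $N^C$ which vanishes off an event of probability $e^{-N^c}$ is $\prec1$.

\begin{lemma}\label{lbasic}
The following hold uniformly in $s$.
\begin{enumerate}
\item[(a)] $\sup_I\big|F_s[1_I]-N|I|/2\pi\big|\prec1$, the supremum being over arcs, and $\max_iw_i(s)\prec1/N$.
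\item[(b)] If $u_i$ depends only on $\theta_i(s)$ and the configuration $\theta(s)$, then
\[
\Big\|\sum_i\Big(w_i(s)-\frac1N\Big)u_i\Big\|_{L^p}\le\frac{Cp^2}N\Big\|\Big(\sum_i|u_i|^2\Big)^{1/2}\Big\|_{L^p}.
\]
\item[(c)] If the frequencies of $u$ lie in an interval of length $CN$, then $W_s[u]\prec N^{-1/2}\|u\|_2$. If $u$ is supported in two arcs of length $n/N$, with $n\ge1$, then $W_s[u]\prec N^{-1}\sqrt n\,\sup|u|$.
\end{enumerate}
The same holds for the ensemble built from $B_j$, $j\le N$, with $N$ replaced by $j$ and the meaning of $\prec$ unchanged.
\end{lemma}

\begin{proof}
As in \cite{Ki08}, the $\Delta_j(\theta)$ are martingale differences, and $|\Delta_j|\le\pi|\alpha_j|\prec j^{-1/2}$. So $\psi_N(\theta)-N\theta\prec1$. Monotonicity and a grid of $N$ points make this uniform in $\theta$, which gives the first part of (a).

Given $\theta(s)$, write $w_i(s)=t_i/\sum_lt_l$ with independent Gamma$(\kappa)$ variables $t_i$. Their sum is independent of the weights, so $w_i(s)=\E[t_i\mid\theta(s),w(s)]/N\kappa$. Jensen's and Burkholder's inequalities give (b) and the rest of (a).

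For (c), divide $\T$ into $N$ equal arcs $I$. Multiplying $u$ by some $e_n$, we may assume in the first case that $\|u'\|_2\le CN\|u\|_2$. Sobolev's inequality on each arc then gives $\sum_I\sup_I|u|^2\le CN\|u\|_2^2$. Both claims now follow from (a) and (b).
\end{proof}

We come to the two identities. Write $\nabla h(\theta)=h(\theta-2\pi/N)-h(\theta)$, and for $0<s<2\pi$ put
\begin{equation}\label{M}
M_{li}(s)=2w_l\,w_i(s)\sin^2\frac s2\,\Big(\cot\frac{\theta_l-\theta_i(s)}2+\cot\frac s2\Big).
\end{equation}

\begin{proposition}\label{pid}
\emph{(i)} Let $\Psi$ be a symmetric $C^1$ function on $\T^N$. With shifts acting on all coordinates,
\begin{equation}\label{shift}
\Psi\Big(\theta-\frac{2\pi}N\Big)-\Psi(\theta)=\int_0^{2\pi}\sum_i\Big(w_i(s)-\frac1N\Big)(\partial_i\Psi)\Big(\theta(s)-\frac sN\Big)\,ds .
\end{equation}
In particular, for $h\in C^1(\T)$,
\begin{equation}\label{shift1}
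F[\nabla h]=\int_0^{2\pi}W_s[h'(\cdot-s/N)]\,ds .
\end{equation}
\emph{(ii)} For symmetric Lipschitz $\Psi$,
\begin{equation}\label{ibp}
\E\big[F[\nabla h]\,\Psi(\theta)\big]=\E\sum_lv_l[h]\,\partial_l\Psi(\theta),\qquad
v_l[h]=\frac1{N\kappa}\int_0^{2\pi}\sum_iM_{li}(s)\,h'\Big(\theta_i(s)-\frac sN\Big)\,ds .
\end{equation}
\emph{(iii)} $|M_{li}(s)|\le C$ and $\max_l\sum_i|M_{li}(s)|\prec1/N$.
\end{proposition}

\begin{proof}
For (i), differentiate $\Psi(\theta(s)-s/N)$ and use that $\theta(2\pi)$ and $\theta(0)$ are the same configuration.

For (ii), fix $s$, condition on $\theta(s)$, and write $w_i(s)=t_i/\sum_lt_l$ as above. Let $\mathcal C(\theta)$ be the left side of (\ref{cot}). The points $\theta_l$ are the solutions of $\mathcal C=-\cot(s/2)$, and
\begin{equation}\label{Cp}
\mathcal C'(\theta_l)=-\frac1{2w_l\sin^2(s/2)},\qquad
t_i\frac{\partial\mathcal C}{\partial t_i}(\theta_l)=w_i(s)\Big(\cot\frac{\theta_l-\theta_i(s)}2+\cot\frac s2\Big).
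\end{equation}
Hence $t_i\,\partial\theta_l/\partial t_i=M_{li}(s)$. Integration by parts in the Gamma density gives
\[
N\kappa\,\E\big[\Psi\,W_s[u]\big]=\E\sum_i(t_i-\kappa)u(\theta_i(s))\Psi=\E\sum_{l,i}M_{li}(s)u(\theta_i(s))\,\partial_l\Psi .
\]
Inserting this in (\ref{shift1}) proves (ii) for $C^1$ functions. The Lipschitz case follows by mollification.

For (iii), the first formula in (\ref{Cp}) says that
\[
\sum_i\frac{w_l\,w_i(s)\sin^2(s/2)}{\sin^2\frac12(\theta_l-\theta_i(s))}=1 .
\]
So $|M_{li}(s)|\le C\min\big(\sqrt{w_lw_i(s)},\,w_lw_i(s)/|\theta_l-\theta_i(s)|\big)$, with distance measured on $\T$. Now apply Lemma \ref{lbasic}(a).
\end{proof}

\subsection{Linear statistics of high frequency}\label{S2.2}
Since $\nabla e_n=(e^{-2\pi\ii n/N}-1)e_n$, the identity (\ref{shift1}) controls $F[e_n]$ unless $n$ is close to a multiple of $N$. We call such frequencies resonant. To treat them, fix exponents $\gamma_m$, $m\ge0$, with
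\begin{equation}\label{gam}
\gamma_m=0\ \text{ if $m=0$ or $4m^2>\beta$},\qquad1-\frac{4m^2}\beta<\gamma_m<1\ \text{ otherwise}.
\end{equation}

\begin{proposition}\label{phf}
Let $0\le m\le\sqrt N$ and $1\le D\le N/2$. Let $f$ be a trigonometric polynomial with $\langle f\rangle=0$, whose frequencies satisfy $|n-mN|\le D$ and also, if $D>1$, $|n-mN|\ge D/2$. Then
\begin{equation}\label{hf}
F[f]\prec(1+m)\sqrt N\,(N/D)^{\gamma_m/2}\|f\|_2 .
\end{equation}
If $f=e_n$, then $\|F[f]\|_{L^2(P)}$ is at most a constant times the right side.
\end{proposition}

\begin{proof}
Let $\hat F_\ell$ and $\hat W_\ell$ be the Fourier coefficients of the $2\pi$-periodic functions $s\mapsto F_s$ and $s\mapsto W_s$. The substitution $s=\psi_N(\theta)-\eta$, and the relation $\frac d{ds}F_s[f]=\frac1NF_s[f']+W_s[f']$, give respectively
\begin{equation}\label{modes}
\hat F_\ell[f]=\frac{e^{\ii\ell\eta}}{\ii\ell}\langle f'\bar B_N^{\,\ell}\rangle\quad(\ell\ne0),\qquad
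\Big(\ell-\frac nN\Big)\hat F_\ell[e_n]=n\hat W_\ell[e_n].
\end{equation}
For $|n-mN|\le N/2$ we have $\sum_{\ell\ne m}(\ell-n/N)^{-2}\le C$. Summing the second formula over $\ell\neq m$ therefore gives
\[
F[f]-\hat F_m[f]=\int_0^{2\pi}W_s[u_s]\,ds,\qquad\int_0^{2\pi}\|u_s\|_2^2\,ds\le C(1+m)^2N^2\|f\|_2^2,
\]
where $u_s$ is deterministic and has no frequencies other than those of $f$. By Lemma \ref{lbasic}(c) this difference is $\prec(1+m)\sqrt N\|f\|_2$. If $m=0$ then $\hat F_0[f]=-N\hat W_0[f]$, and the proof is complete. So let $m\ge1$. It remains to bound $\hat F_m[f]$.

Apply (\ref{modes}) to the ensemble built from $B_j$. For $\ell\ge1$ and $n\ne\ell j$ it gives
\[
\langle e_n\bar B_j^{\,\ell}\rangle=e^{-\ii\ell\eta}\frac{\ell j}{\ell j-n}\hat W_\ell[e_n],
\]
both sides being zero if $n=0$. Suppose that the frequencies of $h$ lie in an interval of length $Cj$, and are all at distance at least $cj$ from $\ell j$. Then Lemma \ref{lbasic}(c) shows
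\begin{equation}\label{off}
\langle h\bar B_j^{\,\ell}\rangle\prec\ell\,j^{-1/2}\|h\|_2 .
\end{equation}
This is also true for $\ell=0$, when the left side vanishes.

Put $h_j=e_{-m(N-j)}f'$ and $Y_j=\langle h_j\bar B_j^{\,m}\rangle$, so that $|\hat F_m[f]|=|Y_N|/m$. By (\ref{psi}), $Y_{j+1}=\langle h_j\bar B_j^{\,m}e^{-\ii m\Delta_j}\rangle$. By rotation invariance, the mean of $e^{-\ii m\Delta_j}$ over $\alpha_j$ is the constant
\begin{equation}\label{cj}
c_j=\E\Big(\frac{1-\alpha_j}{1-\bar\alpha_j}\Big)^m={}_2F_1(-m,m;\kappa j+1;1)=\prod_{l=1}^m\frac{\kappa j+1-l}{\kappa j+l}.
\end{equation}
Here we used $\E|\alpha_j|^{2r}=r!/(\kappa j+1)_r$. Thus $T_j=Y_{j+1}-c_jY_j$ are martingale differences. Taylor's formula gives
\[
e^{-\ii m\Delta_j}-c_j=m(\bar\alpha_j\bar B_j-\alpha_jB_j)+O\big(m^2(|\alpha_j|^2+1/j)\big).
\]
Let $j_0=\lceil2D\rceil$. The frequencies of $h_j$ are within $D$ of $mj$, so for $j\ge j_0$ they are at distance at least $j/2$ from $(m\pm1)j$. Hence (\ref{off}) gives $T_j\prec m^2j^{-1}\|f'\|_2$. Also $Y_{j_0}\prec mj_0^{-1/2}\|f'\|_2$, by (\ref{off}) if $D>1$ and trivially if $D=1$.

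Write $c_{j,N}=\prod_{i=j}^{N-1}c_i$ and $b=\min(4m^2/\beta,2)$. We claim that
\[
c_{j,N}^2\le C(j/N)^be^{-cm^2(N-j)/N}.
\]
Indeed, each factor in (\ref{cj}) has modulus at most one. For $i\ge N/2$ we have $|c_i|\le e^{-cm^2/N}$, as $m\le\sqrt N$. For $i<N/2$ keep only the first $m'=\min(m,\lceil\sqrt\beta\,\rceil)$ factors, whose product is $1-m'^2/\kappa i+O(i^{-2})$. This proves the claim.

Finally $Y_N=c_{j_0,N}Y_{j_0}+\sum_{j\ge j_0}c_{j+1,N}T_j$. Splitting the sum at $j=N/2$ and using (\ref{gam}), we find
\[
\frac{m^2c_{j_0,N}^2}{j_0}+\sum_{j=j_0}^{N-1}\frac{m^4c_{j+1,N}^2}{j^2}\le\frac{Cm^2}N\Big(\frac ND\Big)^{\gamma_m}.
\]
Since $\|f'\|_2\le2mN\|f\|_2$, this proves (\ref{hf}).

For $f=e_n$, every application of Lemma \ref{lbasic}(c) was to a multiple of a single exponential. In that case Lemma \ref{lbasic}(b) with $p=2$ gives the same bound with no logarithm. As $\alpha_j$ is independent of $B_j$, the whole argument then runs in $L^2(P)$ with constant factors.
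\end{proof}

\subsection{The structure function}\label{S2.3}
Put $S_N(n)=N^{-1}\E|F[e_n]|^2$. For $k>0$, let $m$ be an integer nearest to $k$, and define
\begin{equation}\label{env}
\mathcal E(k)=(1+k^2)\,|k-m|^{-\gamma_m}.
\end{equation}

\begin{proposition}\label{pS}
For $n\ge1$ and $k=n/N$,
\begin{equation}\label{SN}
S_N(n)\le C(1+k^2)(|k-m|+1/N)^{-\gamma_m}.
\end{equation}
The structure function $S$ is an even locally integrable function, and $S_N(n)-S(2\pi n/N)\to0$ uniformly for $n/N$ in compact subsets of $\R\setminus\Z$. For $k\in(0,\infty)\setminus\Z$, the function $S(2\pi k)$ is locally Lipschitz, and
\begin{equation}\label{Sb}
S(2\pi k)\le C\mathcal E(k),\qquad\Big|\frac d{dk}S(2\pi k)\Big|\le\frac{C(1+k)^5}{|k-m|^2},\qquad S(2\pi k)=\frac{2k}\beta+O(k^2)\quad(k\le\tfrac12).
\end{equation}
\end{proposition}

\begin{proof}
For $m\le\sqrt N$, (\ref{SN}) is Proposition \ref{phf}. For larger $m$ it follows from $S_N\le N$.

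Take $h=e_n$ and $\Psi=\overline{F[e_n]}$ in (\ref{ibp}). This gives
\begin{equation}\label{exact}
(e^{-2\pi\ii k}-1)S_N(n)=\frac{k^2}\kappa\int_0^{2\pi}e^{-\ii ks}H_s(n)\,ds,\qquad
H_s(n)=\E\sum_{l,i}M_{li}(s)e^{\ii n(\theta_i(s)-\theta_l)} .
\end{equation}
By (\ref{cot}), $H_s(0)=0$. Let $J_s(n)=\E\big[A_s[e_n]\overline{A_0[e_n]}\big]$. From $(e^{\ii x}-1)\cot(x/2)=\ii(e^{\ii x}+1)$ we get
\[
H_s(n+1)-H_s(n)=-2\ii\sin^2\tfrac s2\,\big(J_s(n+1)+J_s(n)\big)+\sin s\,\big(J_s(n+1)-J_s(n)\big).
\]
Here $J_s(0)=1$, while Lemma \ref{lbasic}(b) gives $|J_s(n)|\le C(1+S_N(n))/N$ for $n\ge1$. Summing and using (\ref{SN}), we obtain $|H_s(n)|\le C(1+k)^3$. For $0<k\le\frac12$ we obtain more precisely $H_s(n)=-2\ii\sin^2\frac s2-\sin s+O(k)$. Substitution in (\ref{exact}) shows that
\[
|S_N(n+1)-S_N(n)|\le\frac{C(1+k)^5}{N|k-m|^2}\quad\Big(|k-m|\ge\frac2N\Big),\qquad S_N(n)=\frac{2k}\beta+O(k^2)\quad(k\le\tfrac12).
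\]
By the Arzel\`a--Ascoli theorem, every subsequence of $k\mapsto S_N(\lfloor Nk\rfloor)$ has a further subsequence converging locally uniformly off $\Z$, and the limit obeys the bounds in (\ref{Sb}).

To identify the limit, let $\varphi\in C_c^\infty(\R)$, and take the angles in $[-\pi,\pi)$. Then
\[
\Var\sum_i\varphi(N\theta_i/2\pi)=\frac1N\sum_{n\ne0}|\hat\varphi(2\pi n/N)|^2S_N(n).
\]
By (\ref{SN}) we may pass to the limit on the right. The points $N\theta_i/2\pi$ converge in law to Sine$_\beta$ \cite{KS09}. So the left side tends to (\ref{Sdef}), provided the counts $F[1_I]$ with $|I|\le C/N$ are bounded in $L^4$. Now $\int_0^{2\pi}A_s[1_I]\,ds=|I|$ by (\ref{flow}), and $|F_s[1_I]-F[1_I]|\le1$ by interlacing. Lemma \ref{lbasic}(b) then gives $\|F[1_I]\|_{L^4}\le C+C\|F[1_I]\|_{L^4}^{1/2}$, as required. Thus every limit is $S(2\pi k)$.
\end{proof}

For Theorem \ref{T3} we need a lower bound just above the first resonance.

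\begin{lemma}\label{llow}
Let $\beta>2$. There are $0<c_1<c_2$ and $c>0$ such that, for all small $\delta$,
\[
\int_{1+c_1\delta}^{1+c_2\delta}S(2\pi k)\,dk\ge c\,\delta^{4/\beta}.
\]
\end{lemma}

\begin{proof}
Let $\pi_j(\nu)=\E|\langle e_{j+\nu}\bar B_j\rangle|^2$, which is a probability distribution on $\nu\in\Z$. Its mean is $\langle\psi_j'\rangle-j=0$. By (\ref{flow}) and Lemma \ref{lKN}, $\E\langle(\psi_j')^2\rangle$ is $j$ times the mean reciprocal of a Dirichlet weight, that is, $j(\kappa j-1)/(\kappa-1)$. So $\pi_j$ has variance at most $Cj^2$.

The law of $F_s$ does not depend on $s$. Hence Parseval's identity and (\ref{modes}) give
\begin{equation}\label{pars}
S_j(j+\nu)\ge j^{-1}(j+\nu)^2\pi_j(\nu).
\end{equation}
With (\ref{SN}), this shows that $\pi_j(|\nu|\le cj)\le\frac12$ for some $c>0$ and all large $j$. As the mean is zero, $\max(\nu,0)$ has mean at least $cj/4$. The Paley--Zygmund and Chebyshev inequalities now give $\pi_j(c_1j\le\nu\le c_2j)\ge c$.

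In the proof of Proposition \ref{phf} with $m=1$ we have $\E[Y_N\mid\alpha_1,\dots,\alpha_{j-1}]=c_{j,N}Y_j$, for any $f$. Also $c_{j,N}\ge c(j/N)^{2/\beta}$, by (\ref{cj}). So $\pi_N(\nu)\ge c(j/N)^{4/\beta}\pi_j(\nu)$ for $\nu\ge0$. Take $j=\lfloor\delta N\rfloor$, use (\ref{pars}) for $S_N$, sum over $c_1j\le\nu\le c_2j$, and let $N\to\infty$.
\end{proof}

\section{The $\beta$-ensemble on the real line}\label{S3}

\subsection{Unfolding onto the circle}\label{S3.1}
For $0<\theta<2\pi$ define $x(\theta)$ by $2\pi\int_{x_-}^{x(\theta)}\rho=\theta$, and put
\[
d(\theta)=\min(\theta,2\pi-\theta),\qquad\phi(\theta)=\tau x(\theta),\qquad k(\theta)=\phi'(\theta)=\frac\tau{2\pi\rho(x(\theta))} .
\]
Then $\cS_g(\tau)=\langle|g\circ x|^2S(2\pi k)\rangle$. The function $k$ is analytic on $(0,2\pi)$, and near the end points $x$ is an analytic function of $d^{2/3}$. Hence
\begin{equation}\label{k}
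k\asymp d^{-1/3},\qquad|k^{(r)}|\le C_rd^{-1/3-r},\qquad|k'|\asymp d^{-4/3}\ \text{ for small }d .
\end{equation}
If $\tau$ is admissible, we choose the exponents (\ref{gam}) so that $\gamma_m<1/r_m$ for $m\ge1$. Then $\langle\mathcal E(k)\rangle<\infty$, and so $\cS_g(\tau)<\infty$.

We use the following result, which is \cite[Theorem 2.4]{BEY14}. For every $\epsilon>0$ there is $c>0$ such that the ordered points of (\ref{ens}) satisfy
\begin{equation}\label{rig}
|\lambda_i-x(2\pi i/N)|\le N^{-2/3+\epsilon}\min(i,N+1-i)^{-1/3}\qquad(1\le i\le N)
\end{equation}
with probability at least $1-e^{-N^c}$.

\begin{lemma}\label{lunf}
Let $\epsilon>0$ be small. There are symmetric functions $G,H\ge0$ on $\T^N$, with $G$ Lipschitz and $\E G=1$, such that
\begin{equation}\label{G}
G\le e^{N^\epsilon},\qquad\sum_l|\partial_lG|\le N^{1+\epsilon}G+H,\qquad\E H\le e^{-N^c}.
\end{equation}
The measure $dQ=G(\theta)\,dP$ can be coupled with (\ref{ens}) so that the following holds outside an event of probability $e^{-N^c}$. At most $CN^{2/5}$ points have $d(\theta_i)\le2N^{-3/5}$, and $\lambda_i=x(\theta_i)$ whenever $d(\theta_i)\ge N^{-3/5}/2$.
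\end{lemma}

\begin{proof}
We prove (\ref{G}) with $C\epsilon$ in place of $\epsilon$, which suffices. Let $\ell=N^{-2/3+\epsilon}$ and $\theta_*=\ell^{3/2}$. Choose a smooth increasing bijection $X:[1/N,2\pi-1/N]\to[x_--\ell,x_++\ell]$ which equals $x(\theta)$ for $d\ge\theta_*$ and satisfies
\[
X'\asymp(d+\theta_*)^{-1/3},\qquad|X^{(r)}|\le C(d+\theta_*)^{2/3-r}\quad(r=2,3).
\]
Set $\theta_i=X^{-1}(\lambda_i)$ when all $\lambda_i$ are in the range of $X$. Relative to the circular ensemble, these points have density
\[
G_0={\rm const}\cdot\prod_{i<l}\Big|\frac{X(\theta_i)-X(\theta_l)}{\sin\frac12(\theta_i-\theta_l)}\Big|^\beta\prod_iX'(\theta_i)e^{-\beta NV(X(\theta_i))/2},
\]
which is smooth and positive on $[1/N,2\pi-1/N]^N$. Let $\mathcal R$ be the convex set
\[
1/N\le\theta_1\le\dots\le\theta_N\le2\pi-1/N,\qquad|\theta_i-2\pi i/N|\le N^{-1+2\epsilon}.
\]
By (\ref{rig}) with $\epsilon/2$, outside an event of probability $e^{-N^c}$ we have $d(\theta_i)\ge3/N$ and $|\theta_i-2\pi i/N|\le C\theta_*$ for all $i$.

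To bound the gradient of $\log G_0$ on $\mathcal R$, write
\[
\partial_i\log G_0=\beta\sum_lL(\theta_i,\theta_l)-\frac{\beta N}2V'(X(\theta_i))X'(\theta_i)+O\Big(\frac1{d(\theta_i)}\Big),
\]
where
\[
L(\theta,y)=\frac{X'(\theta)}{X(\theta)-X(y)}-\frac12\cot\frac{\theta-y}2 .
\]
The supremum and the total variation of $L(\theta,\cdot)$ are at most $C/d(\theta)$. Indeed, for $|y-\theta|\le d(\theta)/2$ Taylor's formula gives $|L|\le C/d$ and $|\partial_yL|\le C/d^2$. On each of the two remaining intervals, both terms of $L$ are monotone in $y$ and bounded by $C/d$.

Let $\nu$ be the image of $\rho\,dx$ under $X^{-1}$. On $\mathcal R$, the counting function of the $\theta_l$ differs from that of $N\nu$ by $O(N^{2\epsilon})$. Hence $\sum_lL(\theta,\theta_l)=N\int L(\theta,y)\,\nu(dy)+O(N^{2\epsilon}/d(\theta))$. We take the two terms of $L$ separately, as principal values.

For the first, ${\rm PV}\!\int\rho(y)(x-y)^{-1}dy$ equals $V'(x)/2$ on $[x_-,x_+]$, and equals $V'(x)/2+O(\ell^{1/2})$ within distance $\ell$ of this interval. For the second, the density of $\nu$ is $1/2\pi$ where $d\ge\theta_*$. It is bounded, with modulus of continuity $C(|\theta-\theta'|/\theta_*)^{1/2}$ on $\T$. So its conjugate function is $O(\theta_*/(d+\theta_*))$. Together,
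\[
\int L(\theta,y)\,\nu(dy)=\tfrac12V'(X(\theta))X'(\theta)+O\big(\theta_*/d(\theta)\big).
\]
It follows that on $\mathcal R$ we have $|\partial_i\log G_0|\le CN^{2\epsilon}/d(\theta_i)$, and so $\sum_i|\partial_i\log G_0|\le CN^{1+4\epsilon}$. By convexity, $\log G_0$ varies by at most $CN^{6\epsilon}$ on $\mathcal R$.

Under $P$, the arc $(-1/N,1/N)$ contains $1/\pi$ points on average. With Lemma \ref{lbasic}(a) this gives $P(\mathcal R)\ge\frac12$. Since $\int_{\mathcal R}G_0\,dP\le1$, we conclude that $G_0\le2\exp(CN^{6\epsilon})$ on $\mathcal R$.

Finally, take a Lipschitz function $0\le\chi\le1$ of the ordered points, with $\sum_i|\partial_i\chi|\le CN^2$, which vanishes off $\mathcal R$ and equals one on the typical event above. Put $G=\chi G_0/\E[\chi G_0]$ and $H=G_0\sum_i|\partial_i\chi|/\E[\chi G_0]$.
\end{proof}

Estimates pass from $P$ to $Q$ as follows. If $X\prec Y$, then for each fixed $q$, taking $p=N^\epsilon$,
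\begin{equation}\label{transfer}
\|X\|_{L^q(Q)}\le\|X\|_{L^p(Q)}\le e\|X\|_{L^p(P)}\le N^{C\epsilon}Y .
\end{equation}
The constant $C$ does not depend on $\epsilon$.

We now fix the parameters
\[
R=N^{1/100},\qquad\zeta=N^{-\mu}.
\]
Factors $\zeta^{-C}$ will appear, with $C$ independent of $\mu$. We take $\mu>0$ so small that they are all less than $N^{1/1000}$. We then take $\epsilon$ much smaller than $\mu$. Each estimate of the form $X\prec N^{-c}$ below then implies that $X\to0$ in every $L^q(Q)$.

\subsection{Removal of the edges and the resonances}\label{S3.2}

\begin{lemma}\label{lwave}
Let $n,M\ge1$. Let $a\in C^1(\T)$ be supported in two arcs of length $n/N$, with $|a|\le1$ and $|a'|\le\Lambda$. Suppose that $\dist(k,\Z)\ge\zeta/8$ on $\supp a$, and that $k\le M$ and $|k'|\le\zeta\Lambda$ within distance $2\pi/N$ of $\supp a$. Then $h=ae^{\ii N\phi}/(e^{-2\pi\ii k}-1)$ satisfies $|\nabla h-ae^{\ii N\phi}|\le C\Lambda/N\zeta$, and
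\[
F_s[ae^{\ii N\phi}]\prec\zeta^{-1}\big(M\sqrt n+n\Lambda/N\big).
\]
\end{lemma}

\begin{proof}
The function $b=a/(e^{-2\pi\ii k}-1)$ satisfies $|b|\le C/\zeta$ and $|b'|\le C\Lambda/\zeta$. Also $N\phi(\theta-2\pi/N)=N\phi(\theta)-2\pi k(\theta)+O(\zeta\Lambda/N)$. This gives the first claim, and $|h'|\le C(NM+\Lambda)/\zeta$. For $s=0$ the second claim follows from (\ref{shift1}) and Lemma \ref{lbasic}(a),(c). The law of $F_s$ does not depend on $s$.
\end{proof}

Take a smooth partition of unity $\chi_\delta$, $\delta=1,\frac12,\frac14,\dots$, on $(0,2\pi)$, with $|\chi_\delta^{(r)}|\le C_r\delta^{-r}$. Here $\chi_1$ is supported in $d\ge\frac12$, and the other $\chi_\delta$ in $\delta/2\le d\le2\delta$. Let $\sigma=\sigma_0(\dist(2k,\Z)/\zeta)$, where $\sigma_0$ is smooth and decreasing, equal to one on $[0,\frac12]$ and zero on $[1,\infty)$. Define
\begin{equation}\label{amps}
\tilde a=(g\circ x)\sum_{\delta\ge N^{-3/5}}\chi_\delta,\qquad a=(g\circ x)(1-\sigma)\sum_{\delta>\zeta^{12}}\chi_\delta .
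\end{equation}
By Lemma \ref{lunf}, outside an event of probability $e^{-N^c}$,
\begin{equation}\label{ZF}
Z_N(\tau;g)=F[\tilde ae^{\ii N\phi}]+O(N^{2/5}).
\end{equation}

\begin{proposition}\label{prem}
If $\tau$ is admissible, then $F[(\tilde a-a)e^{\ii N\phi}]\prec\sqrt N\,\zeta^c$ for some $c>0$.
\end{proposition}

\begin{proof}
The function $(\tilde a-a)e^{\ii N\phi}$ is a sum of $O(\log N)$ pieces of two kinds. By (\ref{k}), the amplitude of a piece at scale $\delta$ has $r$-th derivative at most $C_r(\delta^{-4/3}/\zeta)^r$.

The pieces of the first kind are $(g\circ x)(1-\sigma)\chi_\delta e^{\ii N\phi}$, with $N^{-3/5}\le\delta\le\zeta^{12}$. Apply Lemma \ref{lwave} with $n=CN\delta$, $M=C\delta^{-1/3}$ and $\Lambda=C\delta^{-4/3}/\zeta$. The resulting bound is
\[
\sqrt N\delta^{1/6}/\zeta+\delta^{-1/3}/\zeta^2\le2\sqrt N\zeta .
\]

The pieces of the second kind are $u=(g\circ x)\sigma\chi_\delta e^{\ii N\phi}$, with $\delta\ge N^{-3/5}$. Here $\delta^{-4/3}/\zeta\le N^{0.81}$. So repeated integration by parts shows that the $n$-th Fourier coefficient of $u$ is $O((N+|n|)^{-10})$ unless $cN\delta^{-1/3}\le n\le CN\delta^{-1/3}$. We discard these small coefficients. Group the remaining frequencies by the nearest multiple $mN$, and dyadically by their distance to it. Proposition \ref{phf} and the Cauchy--Schwarz inequality in $m$ give
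\begin{equation}\label{two}
F[u]\prec\sqrt N\,\delta^{-1/2}\|u\|_2+\sqrt N\max_{1\le m\le\sqrt\beta/2}\ \max_{1\le D\le N/2}(N/D)^{\gamma_m/2}\|\Pi_{m,D}u\|_2 ,
\end{equation}
where $\Pi_{m,D}$ projects onto the frequencies $|n-mN|\le D$.

If $\delta$ is less than a suitable constant $\delta_0$, the second term is absent. By (\ref{k}), $u$ is then supported on $O(\delta^{-1/3})$ intervals of length $O(\zeta\delta^{4/3})$. So $\|u\|_2^2\le C\delta\zeta$, and $F[u]\prec\sqrt{N\zeta}$.

For the finitely many $\delta\ge\delta_0$, analyticity of $k$ gives $\|u\|_2\le C\zeta^c$. We claim that also, with $r=r_m$,
\begin{equation}\label{mass}
\|\Pi_{m,D}u\|_2^2\le C(D/N)^{1/r}.
\end{equation}
As $\gamma_m<1/r_m$, a weighted geometric mean of these two bounds shows that (\ref{two}) is at most $C\sqrt N\zeta^c$, for a smaller $c$.

To prove (\ref{mass}), let $\lambda=\max(2D/N,N^{-r/(r+1)})$. The set $\{|k-m|\le\lambda\}$ has measure at most $C\lambda^{1/r}$. The part of $u$ on this set contributes at most $C\min(\lambda^{1/r},D\lambda^{2/r})$ to the left side. The rest of $\supp\chi_\delta$ consists of boundedly many intervals on which $k$ is monotone and $|Nk-n|\ge N\lambda/2$. The amplitude of $u$ has bounded variation, uniformly in $N$. One integration by parts therefore bounds each Fourier coefficient of this part by $C/N\lambda$, and it contributes at most $CD/(N\lambda)^2$. For either value of $\lambda$, both contributions are $O((D/N)^{1/r})$.
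\end{proof}

\subsection{Gaussian integration by parts}\label{S3.3}
In this subsection $a\in C^2(\T)$ and $\tilde a\in C^1(\T)$ are any uniformly bounded amplitudes such that
\begin{equation}\label{hyp}
\begin{aligned}
&\supp a\subset\{d\ge\zeta^{13},\ \dist(2k,\Z)\ge\zeta/2\},&\quad&|a'|+|a''|\le\zeta^{-C},\\
&\supp\tilde a\subset\{d\ge N^{-3/5}/2\},&&|\tilde a'|\le C/d .
\end{aligned}
\end{equation}
The amplitudes (\ref{amps}) are an example. Put $f=\tilde ae^{\ii N\phi}$ and $z=N^{-1/2}F[f]-z_0$, where $z_0=O(\sqrt N)$ is deterministic.

\begin{proposition}\label{pstein}
Suppose that $\tau$ is admissible, or that $a$ does not depend on $N$. Then for every polynomial $\Phi$ in $z,\bar z$ of degree $q$,
\begin{equation}\label{stein}
\E_Q\big[N^{-1/2}F[ae^{\ii N\phi}]\,\Phi(z)\big]=\big\langle a\,\overline{\tilde a}\,S(2\pi k)\big\rangle\,\E_Q[\bar\partial\Phi(z)]+o(1)\big(1+\|z\|_{L^{q+1}(Q)}\big)^q .
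\end{equation}
\end{proposition}

\begin{proof}
Call a term negligible if it is bounded by $\E_Q[X(1+|z|+X')^q]$ with $X,X'\prec N^{-c}$. By H\"older's inequality and (\ref{transfer}), such a term is covered by the error in (\ref{stein}).

Near $\supp a$, the functions $k,k',k''$ and $\tilde a'$ are bounded by $\zeta^{-C}$. Let $b=a/(e^{-2\pi\ii k}-1)$ and $h=be^{\ii N\phi}$. By Lemma \ref{lwave} we may replace $F[ae^{\ii N\phi}]$ by $F[\nabla h]$, with an error $O(\zeta^{-C})$.

\smallskip\noindent\emph{Step 1. Localisation.}
Let $\omega,\tilde\omega\ge0$ be fixed even smooth bump functions, rescaled to width $R/N$, with the following properties. The function $\omega$ is supported in $[-R/N,R/N]$ and $\int\omega=1$. The function $\tilde\omega$ equals one on $[-4R/N,4R/N]$ and is supported in $[-5R/N,5R/N]$. For $y\in\T$ put
\[
h_y=\omega(\cdot-y)h,\qquad U_y=F[\nabla h_y],\qquad Y_y=F[\tilde\omega(\cdot-y)f],\qquad z_y=z-N^{-1/2}Y_y .
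\]
Then $F[\nabla h]=\int U_y\,dy$. By Lemma \ref{lbasic}(a), $\sup_y|U_y|\prec N\zeta^{-C}$ and $\sup_y|Y_y|\prec R$. Expand $\Phi(z_y)$ about $z$ to first order. The remainder is negligible, with $X\prec N^{-1/2}R^2\zeta^{-C}$. Up to negligible terms, the left side of (\ref{stein}) is therefore
\begin{equation}\label{three}
N^{-1/2}\int\E_Q[U_y\Phi(z_y)]\,dy+\frac1N\E_Q[\Psi_+\,\partial\Phi(z)]+\frac1N\E_Q[\Psi_-\,\bar\partial\Phi(z)],
\end{equation}
where $\Psi_+=\int U_yY_y\,dy$ and $\Psi_-=\int U_y\overline{Y_y}\,dy$.

\smallskip\noindent\emph{Step 2. The first term of (\ref{three}) is negligible.}
By (\ref{ibp}),
\begin{equation}\label{far}
\E_Q[U_y\Phi(z_y)]=\E\sum_lv_l[h_y]\Big(\Phi(z_y)\,\partial_lG+G\,\partial_l\big(\Phi(z_y)\big)\Big).
\end{equation}
We have $\int|h_y'(\theta)|\,dy\le N\zeta^{-C}$ for each $\theta$. So Proposition \ref{pid}(iii) gives $\max_l\int|v_l[h_y]|\,dy\prec\zeta^{-C}/N$. By (\ref{G}), the terms containing $\partial_lG$ are negligible, with $X\prec N^{-1/2+\epsilon}\zeta^{-C}$. The part coming from $H$ is $O(N^Ce^{-N^c})$, since all other factors are bounded by $N^C$.

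For the other terms, note that $\partial_lz_y=0$ unless $|\theta_l-y|\ge4R/N$, and that $|\partial_lz_y|\le C\sqrt N\,d(\theta_l)^{-1/3}1_{d(\theta_l)\ge N^{-3/5}/2}$. Only $y$ within $R/N$ of $\supp a$ matter. For these, Lemma \ref{lbasic}(a) gives
\begin{equation}\label{grad}
\sup_y\sum_l\frac{|\partial_lz_y|}{|\theta_l-y|}\prec N^{3/2}\zeta^{-C}.
\end{equation}
The points $\theta_i(s)$ which contribute to $v_l[h_y]$ lie within $2R/N$ of $y$. For $|\theta_l-y|\ge4R/N$ and $|\theta-y|\le2R/N$, Cauchy's estimates on the disc of radius $\frac34|\theta_l-y|$ give
\[
\cot\frac{\theta_l-\theta}2=\sum_{r\ge0}\varrho_r\Big(\frac{N(\theta-y)}{2R}\Big)^r,\qquad|\varrho_r|\le\frac{C(2/3)^r}{|\theta_l-y|}.
\]
Put $u_r(\theta)=h_y'(\theta-s/N)\,(N(\theta-y)/2R)^r$. This is $N^2R^{-1}\zeta^{-C}$ times a function covered by Lemma \ref{lwave}, with $n=CR$, $M=\zeta^{-C}$ and $\Lambda=(1+r)N/R$. That lemma and Lemma \ref{lbasic}(c) give
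\[
A_s[u_r]=W_s[u_r]+N^{-1}F_s[u_r]\prec(1+r)NR^{-1/2}\zeta^{-C}.
\]
By (\ref{M}), for all these $l$ we have $|v_l[h_y]|\le\Theta_y/|\theta_l-y|$, where
\[
\Theta_y=\frac CN\max_lw_l\int_0^{2\pi}\sum_r(2/3)^r|A_s[u_r]|\,ds\prec N^{-1}R^{-1/2}\zeta^{-C}.
\]
With (\ref{grad}), the remaining terms of (\ref{far}) are negligible, with $X\prec R^{-1/2}\zeta^{-C}$.

\smallskip\noindent\emph{Step 3. $\Psi_+$ is small.}
Let $\Omega=\omega*\tilde\omega$, so that $\Omega(0)=1$ and $\Omega$ is supported in $[-6R/N,6R/N]$. Then
\[
\Psi_+=\sum_{i,l}\Gamma(\theta_i,\theta_l)f(\theta_l),\qquad\Psi_-=\sum_{i,l}\Gamma(\theta_i,\theta_l)\overline{f(\theta_l)},
\]
where
\[
\Gamma(\theta,\theta')=h(\theta-2\pi/N)\,\Omega(\theta-2\pi/N-\theta')-h(\theta)\,\Omega(\theta-\theta').
\]
Only pairs at distance less than $7R/N$ contribute, and each point has $\prec R$ such neighbours. Shifting both points by $-2\pi/N$ multiplies $\Gamma(\theta,\theta')f(\theta')$ by $e^{-4\pi\ii k(\theta')}$, up to an additive error $O(R\zeta^{-C}/N)$. By (\ref{hyp}), $|e^{-4\pi\ii k(\theta')}-1|\ge c\zeta$ on the support of $\Gamma$. So the function
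\[
\Psi=\sum_{i,l}\frac{\Gamma(\theta_i,\theta_l)f(\theta_l)}{e^{-4\pi\ii k(\theta_l)}-1}
\]
satisfies $\Psi(\theta-2\pi/N)-\Psi(\theta)-\Psi_+\prec R^2\zeta^{-C}$, and $\max_i|\partial_i\Psi|\prec NR\zeta^{-C}$. Now (\ref{shift}) and Lemma \ref{lbasic}(b) give $\Psi_+\prec\sqrt NR\zeta^{-C}$. The second term of (\ref{three}) is thus negligible.

\smallskip\noindent\emph{Step 4. $\Psi_-$ is concentrated.}
By Taylor's formula, $\Gamma(y+u,y)\overline{f(y)}=p_y(u)+O(R^2\zeta^{-C}/N)$, where
\[
p_y(u)=b(y)\overline{\tilde a(y)}\Big(e^{\ii Nk(y)(u-2\pi/N)}\Omega(u-2\pi/N)-e^{\ii Nk(y)u}\Omega(u)\Big).
\]
We have $|\partial_yp_y|\le R\zeta^{-C}$ and $|\partial_up_y|\le N\zeta^{-C}$.

Relabel the points in cyclic order, starting from a uniformly chosen one $\theta_0$. Under $P$, the point $\theta_0$ is uniform and independent of the gaps $\theta_{l+1}-\theta_l$, whose law is invariant under cyclic shifts. By Lemma \ref{lbasic}(a), $\max_{l<N}|\theta_l-\theta_0-2\pi l/N|\prec1/N$. Also, off an event of probability $e^{-N^c}$, all contributing pairs have $|i-l|\le2R$. Hence $\Psi_--\Psi_0\prec R^3\zeta^{-C}$, where
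\[
\Psi_0=\sum_{l=0}^{N-1}\sum_{|i-l|\le2R}p_{\theta_0+2\pi l/N}(\theta_i-\theta_l).
\]
For fixed $\theta_0$, this is a function of the gaps with Euclidean Lipschitz constant at most $N^{3/2}R^2\zeta^{-C}$.

The density of the gaps is $e^{-\mathcal U}$, where $\mathcal U=-\beta\sum_{i<l}\log\sin\frac12(\theta_l-\theta_i)+{\rm const}$ is a sum of convex functions. Consider the convex set on which all gaps are at most $R/N$. Its complement has probability at most $e^{-N^c}$. On this set, the nearest neighbour terms give ${\rm Hess}\,\mathcal U\ge\beta(N/R)^2$. A measure on a convex set with ${\rm Hess}\,\mathcal U\ge\lambda$ satisfies a logarithmic Sobolev inequality with constant $C/\lambda$ \cite{BL00}, so a $1$-Lipschitz function is within $C\sqrt{p/\lambda}$ of its mean in $L^p$. Therefore
\[
\Psi_0-\E[\Psi_0\mid\theta_0]\prec\sqrt NR^3\zeta^{-C}.
\]
By cyclic invariance, $\E[\Psi_0\mid\theta_0]=\sum_l\mathcal P(\theta_0+2\pi l/N)$, where $\mathcal P(y)=\E\sum_{|i|\le2R}p_y(\theta_i-\theta_0)$. As $|\mathcal P'|\le R^2\zeta^{-C}$, this Riemann sum is within $R^2\zeta^{-C}$ of $N\langle\mathcal P\rangle$. We conclude that
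\[
\Psi_--\E\Psi_-\prec\sqrt NR^3\zeta^{-C}.
\]
So in (\ref{three}) we may replace $\Psi_-$ by its mean under $P$.

\smallskip\noindent\emph{Step 5. The mean of $\Psi_-$.}
Put $\hat\Omega(\xi)=\frac1{2\pi}\int\Omega(u)e^{-\ii\xi u}du$. Expanding $p_y$ in a Fourier series and using rotation invariance,
\begin{equation}\label{mean}
\frac1N\E\Psi_-=\Big\langle a\,\overline{\tilde a}\sum_{n\in\Z}\frac{e^{-2\pi\ii n/N}-1}{e^{-2\pi\ii k}-1}\,\hat\Omega(n-Nk)\,S_N(n)\Big\rangle+o(1).
\end{equation}
We have $\sum_n\hat\Omega(n-Nk)=\Omega(0)=1$, and $|\hat\Omega(\xi)|\le C_r\frac RN(1+R|\xi|/N)^{-r}$ for every $r$. Since $R\zeta$ is a positive power of $N$, the terms with $|n/N-k|>\zeta/10$ contribute $o(1)$.

On $\supp a$, the sum of the other terms is bounded by $C\mathcal E(k)$, by (\ref{SN}). By Proposition \ref{pS}, this sum tends to $S(2\pi k)$ at each point where $k\notin\Z$. Under either hypothesis, $\mathcal E(k)$ is integrable on the union over $N$ of the supports of $a$. By dominated convergence, (\ref{mean}) equals $\langle a\,\overline{\tilde a}\,S(2\pi k)\rangle+o(1)$. This proves (\ref{stein}).
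\end{proof}

\subsection{The limit theorems}\label{S3.4}

\begin{proof}[Proof of Theorem \ref{T1}]
Take the amplitudes (\ref{amps}) and $z_0=0$. Both amplitudes tend to $g\circ x$ almost everywhere, so $\langle a\,\overline{\tilde a}\,S(2\pi k)\rangle\to\cS_g(\tau)$. By Propositions \ref{prem} and \ref{pstein}, together with (\ref{transfer}),
\begin{equation}\label{rec}
\E_Q[z\Phi(z)]=\cS_g(\tau)\,\E_Q[\bar\partial\Phi(z)]+o(1)\big(1+\|z\|_{L^{q+1}(Q)}\big)^q .
\end{equation}
With $\Phi=z^{p-1}\bar z^p$ and norms taken in $L^{2p}(Q)$, this gives
\[
\|z\|^{2p}\le C\|z\|^{2p-2}+o(1)(1+\|z\|)^{2p-1}.
\]
So all moments of $z$ are bounded. Then (\ref{rec}) becomes
\[
\E_Q[z^{p+1}\bar z^{p'}]=p'\,\cS_g(\tau)\,\E_Q[z^p\bar z^{p'-1}]+o(1).
\]
By induction and complex conjugation, $\E_Q[z^p\bar z^{p'}]\to\delta_{pp'}\,p!\,\cS_g(\tau)^p$. These are the moments of $\mathcal Z$, and they determine its law. Since $|Z_N|\le CN$, the relation (\ref{ZF}) carries the result over to $N^{-1/2}Z_N$.
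\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We first show that, for every $\tau>0$,
\begin{equation}\label{fatou}
\liminf_{N\to\infty}N^{-1}\Var Z_N(\tau;1)\ge\cS_1(\tau).
\end{equation}
Suppose that $N^{-1}\Var Z_N\to C_0<\infty$ along a subsequence. Take $\tilde a$ from (\ref{amps}) with $g=1$, and choose $z_0$ so that $\E_Qz=0$. By (\ref{ZF}), $\E_Q|z|^2\to C_0$.

Let $0\le a\le1$ be a fixed smooth function with compact support in $\{\theta\in(0,2\pi):2k\notin\Z\}$. Put $z_1=N^{-1/2}F[ae^{\ii N\phi}]$ and $\Sigma=\langle aS(2\pi k)\rangle$. Proposition \ref{pstein} with $\Phi=\bar z$ gives $\E_Q[z_1\bar z]\to\Sigma$. The same proposition, with $a$ in place of $\tilde a$ and $z_0=0$, gives $\E_Q|z_1|^2\to\langle a^2S(2\pi k)\rangle\le\Sigma$. By the Cauchy--Schwarz inequality, $\Sigma\le C_0$. Letting $a$ increase to one almost everywhere proves (\ref{fatou}).

Now let $\tau=\tau_H$. The hypothesis forces $\beta>4$. There is a point $\theta^*$ near which $k-1\asymp|\theta-\theta^*|^{r_1}$, and on one side of it $d\theta\asymp(k-1)^{1/r_1-1}dk$. Apply Lemma \ref{llow} along a geometric sequence of $\delta$ for which the intervals are disjoint. This gives
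\[
\cS_1(\tau_H)\ge c\sum_\delta\delta^{4/\beta+1/r_1-1}=\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Write $k=\tau k_1$, where $k_1$ does not depend on $\tau$. By (\ref{Sb}), $|S(2\pi k)-2k/\beta|$ is at most $Ck^2$ for $k\le\frac12$, and at most $C\mathcal E(k)$ for $k>\frac12$. We have $\langle k^2\rangle=O(\tau^2)$. For small $\tau$ the set $\{k>\frac12\}$ lies near the edges, where $d\theta\asymp\tau^3k^{-4}dk$, so it contributes $O(\tau^3)$. Since $2k\rho/\beta=\tau/\pi\beta$, the first claim follows.

For the second claim we use two results on $\rho_{(2)}$. By \cite[Theorems 1 and 2]{QV25}, for $x>0$ the function $\rho_{(2)}(x)-1$ is a linear combination, with absolutely summable coefficients, of functions ${\rm Re}\,q_n(2\pi x)$, $n\ge1$, with $|q_n|\le1$. Moreover $q_0=1$, and $q_n'(x)$ is a linear combination of $q_{n-1},q_n,q_{n+1}$ whose coefficients are polynomials in $n$ and $1/x$. By \cite[Lemma 3.1]{As26}, $\sup_{x\ge1}|q_n(x)|$ decays faster than any power of $n$. Hence $\rho_{(2)}$ is bounded, and each of its derivatives is bounded on $|x|\ge1$.

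Fix $A>0$, and let $k\to\infty$ with $\dist(k,\Z)\ge k^{-A}$. Put $T=k^{2A+6}$, and let $\varphi\in C_c^\infty(\R)$ equal one near the origin. Then
\[
\frac1{2\pi}\int S(2\pi k+\xi/T)\,\hat\varphi(\xi)\,d\xi=1+\int(\rho_{(2)}(x)-1)\,\varphi(x/T)\,e^{2\pi\ii kx}\,dx .
\]
By (\ref{Sb}), the left side is $S(2\pi k)+o(1)$. Split the integral on the right with a fixed smooth cutoff equal to one on $[-1,1]$. The inner part tends to zero by the Riemann--Lebesgue lemma. The outer part is $O(Tk^{-r})$ for every $r$, by integration by parts. So $S(2\pi k)\to1$.

It remains to bound the contribution to $\cS_g(\tau)$ of the set where $\dist(k,\Z)<k^{-A}$. The function $k_1$ is analytic and nonconstant, and $|k_1'|\ge c$ near the edges. So $\{|k-m|\le2m^{-A}\}$ has measure at most $Cm^{-cA}$, uniformly in $\tau\ge1$, with $c$ independent of $A$. For large $\tau$ we have $k\ge c\tau$ and $S(2\pi k)\le Ck^2$. The contribution is therefore at most $C\sum_{m\ge c\tau}m^{2-cA}$, which tends to zero if $A$ is large.
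\end{proof}

\begin{remark}
1. Apply Theorem \ref{T1} with $g$ a linear combination of the functions $e^{\ii ux}$. It shows that, for admissible $\tau$, the process $u\mapsto N^{-1/2}\sum_je^{\ii(N\tau+u)\lambda_j}$ converges in finite dimensional distributions to a stationary complex Gaussian process with covariance
\[
\int_{x_-}^{x_+}e^{\ii(u-u')x}\rho(x)\,S(\tau/\rho(x);\beta)\,dx .
\]
This is a counterpart, for general $\beta$ and $V$, of the bulk scaled covariance of the Gaussian unitary ensemble studied in \cite{Ok19,Fo21}.\\
2. The results above concern times of exact order $N$. We have not treated times $o(N)$, which include the dip, nor potentials with several cuts. At times which are not admissible we have proved only (\ref{fatou}) and Theorem \ref{T3}. The rate of divergence in that theorem, and the limit law there, are not determined here.
\end{remark}

\end{document}
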